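# Stability of weak Riemann solutions for general systems of viscous conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak Riemann solution of a strictly hyperbolic, genuinely nonlinear $n\times n$ system is time-asymptotically stable for the viscous system. Shocks and rarefactions may occur in any families, with independent strengths. The viscosity may be strictly stable in the sense of Majda and Pego, or degenerate of Kawashima type. No convex entropy and no localization of the perturbation are assumed. The theorem also allows contact discontinuities that satisfy the structural conditions of Liu and Xin.

## 1. Introduction

Consider
$$u_t+f(u)_x=(B(u)u_x)_x,\qquad u(0,x)=u^{\rm in}(x)\in\mathbb R^n,\qquad u^{\rm in}(\pm\infty)=u_\pm. \tag{1.1}$$
A classical problem is to show that $u$ converges, as $t\to\infty$, to the viscous version of the Riemann solution with data $u_\pm$.

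### Previous results

For general systems, stability is known for weak shocks [6, 14, 16, 18, 23], rarefactions [8, 24], contact waves [15, 25], and shocks combined with contacts [26].

Patterns containing both a shock and a rarefaction are harder. This problem was posed by Matsumura and Nishihara [19]. Kang, Vasseur and Wang solved it for the barotropic and the full Navier–Stokes equations [12]. See [7, 10] for other gas-dynamical patterns and models.

To our knowledge, the best result for general systems is that of Meng [20], with its companion paper by Kwon, Meng and Vasseur [13]. It treats a 1-shock combined with an $n$-shock or an $n$-rarefaction, also as planar waves in several dimensions. It requires a strictly convex entropy, a positive definite viscosity, and waves in the two *extremal* families. The last restriction arises because a scalar weight on the relative entropy damps transverse modes only when they all travel to the same side of the wave.

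We remove these three restrictions in one dimension. Our starting point is the idea of He, Huang, Liu and Xu [8], who treat a single rarefaction with $B=I$. They replace the entropy by separate weights for the characteristic modes and an $L^2$ version of the Glimm–Bony interaction potential [2, 5].

### Hypotheses

Let $f,B$ be smooth near $u_*$. A star denotes evaluation at $u_*$. Assume that $A=Df$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, with dual bases of left and right eigenvectors $l_j,r_j$. Put
$$\gamma_j=D\lambda_j\,r_j=l_jD^2f[r_j,r_j].$$
If $\gamma_j^*\ne0$, the field is *genuinely nonlinear* and we normalize $\gamma_j\equiv1$. Otherwise we normalize $|r_j|=1$.

We assume one of the following conditions.

**(V1) Strictly stable viscosity [17].** For some $c>0$ and all real $\xi$, the eigenvalues of $-\mathrm i\xi A_*-\xi^2B_*$ have real part at most $-c\xi^2$. In this case put $w=w^{II}=u$.

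**(V2) Degenerate viscosity of Kawashima type.** The first $n_1$ rows of $B$ vanish, and $B_*r_j^*\neq0$ for all $j$. There are local coordinates $w(u)=(w^I,w^{II})\in\mathbb R^{n_1}\times\mathbb R^{n-n_1}$ and an invertible matrix $P(u)$ such that, identically,
$$P\,[u_t+f(u)_x-(Bu_x)_x]=A^0(w)w_t+A^1(w)w_x-\big(0,\ b(w)w^{II}_{xx}+g(w)[w_x,w_x]\big). \tag{1.2}$$
Here $A^0$ is block diagonal, $A^0$ and $b$ are symmetric positive definite, and $A^1_{11}(w)$ and $A^1_*$ are symmetric. For each family $i$ carrying a shock we also make the usual noncharacteristic assumption
$$\det(A^1_{11}-\lambda_iA^0_{11})_*\ne0. \tag{1.3}$$

A *Riemann pattern* is a sequence $u_-=u_0,u_1,\dots,u_n=u_+$ such that, for each $i$, either $u_{i-1}=u_i$ or the two states are joined in one of these ways:

- $i\in\mathcal S$: by a Lax $i$-shock of speed $\sigma_i$ in a genuinely nonlinear field.
- $i\in\mathcal R$: by an $i$-rarefaction in a genuinely nonlinear field.
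- $i\in\mathcal C$: by a *flat contact*. This means that the segment $[u_{i-1},u_i]$ is an integral curve of $r_i$ on which $\lambda_i\equiv\sigma_i$ and $l_i$ is constant.

Flatness is the pair of structural conditions of Liu and Xin [15]. Put $\delta_i=|u_i-u_{i-1}|$ and $\delta=\sum\delta_i$.

Section 2 defines the corresponding smooth waves $U_i$: shifted viscous shocks $S_i(x-\sigma_it-X_i(t))$, smoothed rarefactions, and viscous contact waves. Their superposition is
$$\bar u=u_-+\sum_i(U_i-u_{i-1}).$$

### Main result

**Theorem.** *Assume (V1) or (V2). There are $\varepsilon_0,C>0$ with the following property. Take any Riemann pattern with $\max_i|u_i-u_*|\le\varepsilon_0$ and any data with*
$$\mathcal N:=\|u^{\rm in}-u_-\|_{L^2(\mathbb R_-)}+\|u^{\rm in}-u_+\|_{L^2(\mathbb R_+)}+\|u^{\rm in}_x\|_{H^1}\le\varepsilon_0 .$$
*Then (1.1) has a unique global strong solution, and there are $C^1$ shifts $X_i$, $i\in\mathcal S$, such that*
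$$\sup_{t\ge0}\|u-\bar u\|_{H^2}^2+\int_0^\infty\Big(\|(u-\bar u)_x\|_{H^1}^2+\sum_{i\in\mathcal S}\delta_i\dot X_i^2\Big)dt\le C(\mathcal N^2+\delta^{1/3}), \tag{1.4}$$
$$\|(u-\bar u)(t)\|_{L^\infty}\to0,\qquad \dot X_i(t)\to0\qquad(t\to\infty). \tag{1.5}$$
*In (1.5) the smoothed rarefactions may be replaced by the centered fans.*

If all fields are genuinely nonlinear, Lax's theorem joins any two states near $u_*$ by a Riemann pattern. The theorem then describes the large-time behavior of all small solutions. In particular it applies to every such flux with $B=I$.

It also applies to viscous, resistive, heat-conducting planar magnetohydrodynamics of a polytropic ideal gas in Lagrangian coordinates, at states where the normal field and the transverse field $\mathbf b$ are nonzero. This system satisfies (V2), with $w^I$ the specific volume and $A^1_{11}=0$. Along the entropy wave, the pressure $p$, the velocity $\mathbf u$ and $\mathbf b$ are constant. The conserved variables are affine in the specific volume there, and the left eigenvector is parallel to $(p+|\mathbf b|^2/2,-\mathbf u,-\mathbf b,1)$. So this contact is flat, and all weak patterns of fast waves, slow waves and the entropy wave are stable.

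We use $H^2$ data, whereas [12, 13] use $H^1$. Non-flat contacts, such as rotational Alfvén waves, are not covered. Section 6 shows that (1.4) can fail for them.

**Method.** Each characteristic mode satisfies a local energy balance. Two interaction potentials, adapted from [8], control products of distinct modes and the passage of a mode through a wave of another family. The second goes back to Goodman's weights [6]. We then use a compensating matrix of Kawashima type [3, 4] to give each mode its exact effective viscosity $l_jBr_j$. This reduces every shock, extremal or not, to the scalar shift and Poincaré argument of [11, 12]. Contacts are handled by a variant of the heat-kernel estimate of [9].

## 2. The waves

Constants $c,C>0$ depend only on the system and $u_*$. We write $\|\cdot\|$ for the $L^2$ norm, and set
$$\tau=1+t,\qquad\kappa=\min(\delta,1/\tau),\qquad b_j=l_j^*B_*r_j^* .$$
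Throughout, $\varepsilon$ is small and $\delta+\max|u_i-u_*|\le\varepsilon$. In this section the shifts are arbitrary $C^1$ functions with $X_i(0)=0$ and $\dot X_i=O(\varepsilon)$. To each wave we attach a density $\rho_i\ge0$. For an absent wave, $U_i\equiv u_i$ and $\rho_i=0$.

We first check that $b_j>0$. Under (V1), this follows from the eigenvalue expansion $-\mathrm i\xi\lambda_j^*-b_j\xi^2+O(\xi^3)$. Under (V2), comparing coefficients in (1.2) gives
$$P=A^0Dw,\qquad PA=A^1Dw,\qquad PB=\operatorname{diag}(0,b)Dw. \tag{2.1}$$
Let $\mathsf S=(Dw^TA^0Dw)_*>0$. Then $\mathsf SA_*$ is symmetric, so $l_j^*$ is a positive multiple of $(\mathsf Sr_j^*)^T$. Also $\mathsf SB_*$ is symmetric and nonnegative, with kernel $\ker B_*$. Hence $b_j>0$.

In both cases $B(u)u_x=\beta(u)w^{II}_x$ for a smooth matrix $\beta$.

### Shocks

The following is the construction of [17, 21]. We include the proof to record the estimates.

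**Lemma 1.** *For $i\in\mathcal S$ there is a viscous profile $S_i$ from $u_{i-1}$ to $u_i$ such that $s=-l_i^*(S_i-u_{i-1})$ increases from $0$ to $m_i\simeq\delta_i$, with $s(0)=m_i/2$, and*
$$s'=\frac{1+O(\varepsilon)}{2b_i}\,s(m_i-s),\qquad S_i'=-s'\,(r_i^*+O(\varepsilon)),\qquad |S_i^{(k)}|\le Cs'\quad(1\le k\le5). \tag{2.2}$$

*Proof.* Consider $B(S)S'=f(S)-f(a)-\sigma(S-a)$, with parameters $(a,\sigma)$ near $(u_*,\lambda_i^*)$. Under (V1), $B$ is invertible and this is an ODE.

Under (V2), (2.1) shows that $B$ has range $\{0\}\times\mathbb R^{n-n_1}$ and that $P_{12}=0$. The first $n_1$ equations form a constraint whose $w^I$-derivative is $P_{11}^{-1}(A^1_{11}-\sigma A^0_{11})$. By (1.3) they determine $w^I$. The remaining equations are an ODE for $w^{II}$, since the lower block of $\beta$ is invertible.

The linearization at the base point is $B_*p'=(A_*-\lambda_i^*)p$. Its zero eigenvalue has eigenvector $r_i^*$ and is simple because $b_i\ne0$. A nonzero imaginary eigenvalue would give $(A_*-\lambda_i^*)p=\mathrm i\xi B_*p$ with $p\neq0$. This contradicts (V1). Under (V2), pairing with $\mathsf S\bar p$ and taking imaginary parts gives $B_*p=0$. Then $p\parallel r_i^*$, again a contradiction.

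The center manifold theorem therefore gives invariant curves $S=\Psi(s,a,\sigma)$, of any prescribed finite smoothness, that contain all nearby equilibria. We parametrize them by $s=-l_i^*(S-a)$, so that $\Psi_s=-r_i^*$ at the base point. Write the reduced equation as $s'=Q(s,a,\sigma)$.

At the base parameters, applying $l_i^*$ to the profile equation gives
$$-(b_i+O(s))Q=\tfrac12s^2+O(s^3).$$
Hence $Q_{ss}=-1/b_i+O(\varepsilon)$ in the range of interest. For $(a,\sigma)=(u_{i-1},\sigma_i)$, the function $Q$ vanishes at $0$ and at $m_i=-l_i^*(u_i-u_{i-1})$. The Lax condition gives $m_i>0$ and $m_i\simeq\delta_i$. This proves the first formula in (2.2). The others follow by the chain rule. ∎

Set $U_i=S_i(x-\sigma_it-X_i)$ and $\rho_i=s'(x-\sigma_it-X_i)$. By (2.2), $\min(s,m_i-s)(\xi)\le m_ie^{-cm_i|\xi|}$.

The first nonzero eigenvalue of the Legendre operator is $2$, so (see also [11])
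$$\int_0^1\Big|F-\int_0^1F\Big|^2dy\le\frac12\int_0^1y(1-y)|F'|^2dy .$$
Substituting $y=s/m_i$ and using (2.2), we obtain, for $z\in H^1$,
$$\int\rho_iz^2\le\frac1{m_i}\Big(\int\rho_iz\Big)^2+(1+C\varepsilon)\,b_i\|z_x\|^2. \tag{2.3}$$

### Rarefactions

Let $\omega_-=\lambda_i(u_{i-1})$, $\omega_+=\lambda_i(u_i)$ and $m=\omega_+-\omega_-\simeq\delta_i$. Following [19], solve
$$\omega_t+\omega\omega_x=0,\qquad\omega(0,x)=\omega_0(x)=\tfrac12(\omega_++\omega_-)+\tfrac m2\tanh x .$$
Let $U_i$ be the point of the rarefaction curve with $\lambda_i(U_i)=\omega$, and put $\rho_i=\omega_x$. Then $U_i$ solves the inviscid system, and its difference from the centered fan tends to zero uniformly [19].

Write $x=\xi+t\omega_0(\xi)$ and $j=1+t\omega_0'(\xi)$. Then $\omega_x=\omega_0'/j\le C\kappa$ and $\omega_{xx}=\omega_0''/j^3$. Since $\partial_x=j^{-1}\partial_\xi$ and $|\omega_0^{(k)}|\le C_k\omega_0'$, we get $|\partial_x^k\omega|\le C_k\omega_0'/j^3$ for $k\ge2$. As $\omega_0'\simeq me^{-2|\xi|}$,
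$$\|\partial_x^k\omega\|_{L^1}\le C_k\int_0^m\frac{ds}{(1+ts)^2}\le C_k\kappa\qquad(k\ge2).$$
Thus the residual $-(B(U_i)U_{i,x})_x$ of $U_i$ in (1.1) is $O(\kappa)$ in $W^{3,1}$.

### Contacts

Write the segment as $\hat U=u_{i-1}+\theta r$, with $\theta$ between $0$ and $m=\pm\delta_i$, where $r$ is the constant value of $r_i$. On the segment define
$$\nu(\theta)=l_iBr\ge c,\qquad\psi(\theta)=\sum_{k\ne i}\frac{l_kBr}{\lambda_k-\sigma_i}\,r_k .$$
Then $(A-\sigma_i)\psi=Br-\nu r$.

Let $\Theta$ solve $(\nu(\Theta)\Theta')'+\frac\xi2\Theta'=0$ with $\Theta(-\infty)=0$ and $\Theta(+\infty)=m$. It is obtained by Schauder's theorem from the equivalent relation
$$\Theta'(\xi)=\frac{\rm const}{\nu(\Theta(\xi))}\exp\Big(-\int_0^\xi\frac{s\,ds}{2\nu(\Theta(s))}\Big),\qquad\int\Theta'=m .$$
This relation also gives $|\Theta^{(k)}|\le C_k\delta_ie^{-\alpha\xi^2}$ for $k\geq1$, with a fixed $\alpha>0$. With $y=x-\sigma_it$, set
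$$\theta=\Theta(y/\sqrt\tau),\qquad\hat U_i=u_{i-1}+\theta r,\qquad U_i=\hat U_i+\psi(\theta)\theta_x,$$
$$h_i=\sqrt{\alpha/(\pi\tau)}\,e^{-\alpha y^2/\tau},\qquad\rho_i=\delta_ih_i .$$
Then $\theta_t+\sigma_i\theta_x=(\nu\theta_x)_x$ and $|\partial_x^k\theta|\le C_k\tau^{-(k-1)/2}\rho_i$ for $k\ge1$. The residual of $U_i$ in (1.1) is
$$\partial_x\big\{\nu\theta_xr+\psi\,(\nu\theta_x)_x+f(U_i)-\sigma_iU_i-B(U_i)U_{i,x}\big\}.$$
Expand the bracket about $\hat U_i$. The term $f(\hat U_i)-\sigma_i\hat U_i$ is constant. The terms linear in $\theta_x$ cancel by the choice of $\psi$. What remains consists of smooth functions of $(\theta,\theta_x)$ multiplied by $\theta_x^2$ or $\theta_{xx}$. So the residual and its first three derivatives are $O(\rho_i/\tau)$, and the residual is $O(\kappa)$ in $W^{3,1}$.

### The superposition

For all three types of wave,
$$\|\rho_i\|_{L^1}+\|\rho_i\|_{L^\infty}\le C\delta_i,\qquad|U_{i,t}|+|\partial_x^kU_i|\le C\rho_i\quad(1\le k\le5).$$
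Put $\mathbf r_i=(r_i,-\lambda_ir_i)$. The constructions also give
$$(U_{i,x},U_{i,t})=\begin{cases}-\rho_i\,(\mathbf r_i(\bar u)+O(\varepsilon)),&i\in\mathcal S,\\ \phantom{-}\rho_i\,(\mathbf r_i(\bar u)+O(\varepsilon)),&i\in\mathcal R,\\ \theta_x\,\mathbf r_i(\hat U_i)+O(\tau^{-1/2}\rho_i),&i\in\mathcal C.\end{cases} \tag{2.4}$$
Let $\rho=\sum\rho_i$ and $d_i=|\bar u-U_i|$.

**Lemma 2.** *For $j\neq i$,*
$$\int\rho_i(d_i+\rho_j)\le C\kappa. \tag{2.5}$$
*If moreover $i\in\mathcal C$, then*
$$\int h_id_i^2\le C\kappa^2,\qquad\int h_i\rho_j\le C\tau^{-1/2}\kappa. \tag{2.6}$$
*Finally,*
$$\bar u_t+f(\bar u)_x-(B(\bar u)\bar u_x)_x=-\sum_{i\in\mathcal S}\dot X_iU_{i,x}+\mathcal E,\qquad\|\mathcal E\|_{W^{3,1}}\le C\kappa. \tag{2.7}$$

*Proof.* Let $c_0$ be one third of the smallest gap between the $\lambda_i^*$. For $t>0$, the intervals $Z_i=\{|x-\lambda_i^*t|\le c_0t\}$ are disjoint. For each type of wave, the mass of $\rho_i$ outside $Z_i$ is at most $C\delta_ie^{-c\delta_it}\le C\kappa$. Since
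$$\bar u-U_i=\sum_{j<i}(U_j-u_j)+\sum_{j>i}(U_j-u_{j-1}),$$
we have $d_i\le C\kappa$ on $Z_i$ and $d_i\le C\delta$ everywhere. Outside $Z_i$, both the supremum and the integral of $h_i$ are $O(e^{-ct})$. Splitting the integrals over $Z_i$ and its complement, and using $\kappa\ge\delta/\tau$, gives (2.5) and (2.6).

The error $\mathcal E$ is the sum of the individual residuals and
$$\sum_i\Big[(A(\bar u)-A(U_i))U_{i,x}-\big((B(\bar u)-B(U_i))U_{i,x}\big)_x\Big].$$
This expression and its first three derivatives are bounded by $C\sum_i\rho_i(d_i+\sum_{j\ne i}\rho_j)$. Now use (2.5). ∎

## 3. The perturbation

We use the standard local theory; see [1] for (V1) and [4, 22] for (V2). Fix a smooth step $u^s$ from $u_-$ to $u_+$. For data in $u^s+H^2$ with values near $u_*$, there is a unique maximal strong solution, with $u-u^s\in C_tH^2$ and $w^{II}_x\in L^2_{t,\rm loc}H^2$. It continues as long as $\|u-u^s\|_{H^2}$ stays bounded and $u$ stays in a fixed small ball about $u_*$. The top-order energy identities below are justified in this class by Friedrichs mollification.

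Define
$$v=u-\bar u,\qquad z_j=l_j(\bar u)v,\qquad\zeta_j=l_j^*v,\qquad\phi=w(u)-w(\bar u).$$
Choose the shifts by
$$\dot X_i=\frac1{m_i}\int\rho_iz_i\,dx,\qquad X_i(0)=0\qquad(i\in\mathcal S). \tag{3.1}$$
The right side is bounded, continuous in $t$ and Lipschitz in $X$. So the shifts exist and are $C^1$ as long as $u$ exists.

In Sections 3 and 4 we assume
$$\|v(t)\|_{H^2}\le\varepsilon. \tag{3.2}$$
Then $|\dot X_i|\le C\|v\|_{L^\infty}\le C\varepsilon$, so Section 2 applies. By (2.7),
$$v_t+(A(\bar u)v+N-V)_x=F_0:=\sum_{i\in\mathcal S}\dot X_iU_{i,x}-\mathcal E, \tag{3.3}$$
where
$$N=f(u)-f(\bar u)-A(\bar u)v,\qquad V=B(u)u_x-B(\bar u)\bar u_x .$$

Let $\chi=(\sum_{j<k}z_j^2z_k^2)^{1/2}$. The dissipation is $\mathcal D=D_1+D_2+G+T+K+Y$, where
$$D_1=\|v_x\|_{H^1}^2,\qquad D_2=\|\phi^{II}_{xx}\|_{H^1}^2,\qquad Y=\int\chi^2,$$
$$G=\sum_{i\in\mathcal S\cup\mathcal R}\int\rho_iz_i^2,\qquad T=\sum_{i\ne j}\int\rho_iz_j^2,\qquad K=\tau^{-1/2}\sum_{i\in\mathcal C}\int\rho_iz_i^2 .$$
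Errors will be measured by
$$\mathfrak s=\varepsilon^{1/2}\mathcal D^{1/2}+\kappa,\qquad\mathfrak e=\varepsilon^{1/2}\mathcal D+\kappa^{4/3}.$$
We have $\kappa\le\varepsilon$ and $\|v\|_{L^\infty}^2\le\|v\|\|v_x\|\le\varepsilon\mathcal D^{1/2}$. Young's inequality therefore gives
$$\mathfrak s\mathcal D^{1/2}+\mathfrak s^2+\kappa\|v\|_{L^\infty}\le C\mathfrak e. \tag{3.4}$$

Next, $\rho_i\le C\varepsilon$ for all $i$, and $\rho_i\le C\varepsilon\tau^{-1/2}$ for contacts. Also $m_i\dot X_i^2\le\int\rho_iz_i^2$ by (3.1), and $W^{3,1}\subset H^2$. Hence
$$\|\rho v\|^2\le C\varepsilon\mathcal D,\qquad\|F_0\|_{H^2}\le C\mathfrak s. \tag{3.5}$$

Let $\Phi$ be smooth. Since $\|u-u_*\|_{W^{1,\infty}}+\|u_x\|_{H^1}\le C\varepsilon$, multiplication by $\Phi(u)-\Phi(u_*)$ has norm $O(\varepsilon)$ on $H^k$ for $0\le k\le2$. The same holds with $\bar u$ in place of $u$. If $|\partial_x^k\vartheta|\le C\rho$ for $0\le k\le2$, the chain rule gives
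$$\|(\Phi(u)-\Phi(\bar u))\vartheta\|_{H^2}\le C(\|\rho v\|+\varepsilon\|v_x\|_{H^1})\le C\varepsilon^{1/2}\mathcal D^{1/2}.$$
Apply these product estimates to identities such as
$$V=B(u)v_x+(B(u)-B(\bar u))\bar u_x=\beta(u)\phi^{II}_x+(\beta(u)-\beta(\bar u))\bar w^{II}_x ,$$
where $\bar w=w(\bar u)$. They yield
$$\|z_x\|+\|V\|+\|\phi_x\|_{H^1}\le C\mathcal D^{1/2}, \tag{3.6}$$
$$\|z_x-\zeta_x\|+\|V-B_*v_x\|_{H^1}+\|V-\beta_*\phi_x^{II}\|_{H^2}+\|v_t+A_*v_x-V_x\|_{H^1}\le C\mathfrak s. \tag{3.7}$$

## 4. The estimates

We construct four functionals that control $D_2,Y,T,K$ respectively, each with an error $O(\mathfrak e)$. Large multiples of them can then be added to the basic energy.

### 4.1 Derivatives

**Lemma 3.** *There is a functional $H\simeq\|\phi_x\|_{H^1}^2$ with $H'+cD_2\le C\mathfrak e$.*

*Proof under (V1).* Let $\mathsf P=-\mathrm i\xi A_*-\xi^2B_*$ with $\xi\ne0$. For $s\ge0$,
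$$ce^{-C\xi^2s}|a|\le|e^{s\mathsf P}a|\le Ce^{-c\xi^2s}|a|.$$
For small $\xi$ this follows by diagonalizing $A_*-\mathrm i\xi B_*$. For the remaining $\xi$, the matrices $\mathsf P/\xi^2$ lie in a compact set of matrices with spectrum in the open left half-plane. Therefore
$$\mathsf M(\xi)=\xi^2\int_0^\infty e^{s\mathsf P^\dagger}e^{s\mathsf P}ds$$
satisfies $cI\le\mathsf M\le CI$ and $\mathsf M\mathsf P+\mathsf P^\dagger\mathsf M=-\xi^2I$.

Put $H=\int(\xi^2+\xi^4)\,\hat v^\dagger\mathsf M\hat v\,d\xi$. By (3.7), $\|v_t+A_*v_x-B_*v_{xx}\|_{H^1}\le C\mathfrak s$. Plancherel's theorem gives $H'\le-D_2+C\mathfrak sD_2^{1/2}$, and (3.4) concludes.

*Proof under (V2).* Put $\mathcal A=(A^0)^{-1}A^1$ and $(\tilde b,\tilde g)=(A^0_{22})^{-1}(b,g)$. Subtracting the equations for $w$ and $\bar w$ gives
$$\phi_t+\mathcal A(w)\phi_x=F_1+\big(0,\ \tilde b(w)\phi^{II}_{xx}+F_2\big),$$
where
$$F_1=Dw(\bar u)F_0-(\mathcal A(w)-\mathcal A(\bar w))\bar w_x,$$
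$$F_2=(\tilde b(w)-\tilde b(\bar w))\bar w^{II}_{xx}+\tilde g(w)[w_x,w_x]-\tilde g(\bar w)[\bar w_x,\bar w_x].$$
The product estimates give $\|F_1\|_{H^2}+\|F_2\|_{H^1}\le C\mathfrak s$. For $k=1,2$ and $\varphi=\partial_x^k\phi$,
$$\begin{aligned}\frac12\frac d{dt}\int\varphi\cdot A^0\varphi={}&\frac12\int\varphi\cdot A^0_t\varphi-\int\varphi\cdot A^1\varphi_x+\int A^0\varphi\cdot\big(\partial_x^kF_1-[\partial_x^k,\mathcal A]\phi_x\big)\\&-\int(A^0_{22}\varphi^{II})_x\cdot\partial_x^{k-1}(\tilde b\phi^{II}_{xx}+F_2).\end{aligned}$$

The first integral is $O(\varepsilon\mathcal D)$, because $\|w_t\|_{L^\infty}\le C(\varepsilon+D_2^{1/2})$ and $\|\varphi\|\le C\min(\varepsilon,\mathcal D^{1/2})$.

In the second, the symmetric part of $A^1$ contributes $O(\varepsilon\mathcal D)$ after integration by parts. The skew part is $O(\varepsilon)$ and has zero $11$ block. After integrating by parts in its $21$ block, the extra derivative falls only on $\varphi^{II}$ or on a coefficient. So it also contributes $O(\varepsilon\mathcal D)$.

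The third integral is $O(\mathfrak e)$, since the commutator has norm at most $C\varepsilon\|\phi_x\|_{H^1}$. The last term equals $-\int\varphi_x^{II}\cdot b\varphi_x^{II}+O(\mathfrak e)$. Summing over $k$ proves the lemma with $H=\frac12\sum_{k=1}^2\int\partial_x^k\phi\cdot A^0\partial_x^k\phi$. ∎

### 4.2 A local energy balance for each mode

Unless stated otherwise, $A,\lambda_j,l_j,r_j,\gamma_j$ are now evaluated at $\bar u$. Put $e_j=z_j^2/2$ and $\mathsf B_{jk}=l_j^*B_*r_k^*$. Taylor's formula gives
$$l_jN=\tfrac12\gamma_jz_j^2+\sum_{k\ne j}c_{jk}(\bar u)z_k^2+M_j,\qquad|M_j|\le C(\chi+|z|^3), \tag{4.1}$$
with smooth $c_{jk}$. Since $\||v|^3\|\le\|v\|^2\|v_x\|$,
$$\|M_j\|\le C(Y^{1/2}+\varepsilon^2\mathcal D^{1/2}). \tag{4.2}$$
Set
$$p_j=M_j-l_jV,\qquad q_j=\tfrac13\gamma_jz_j^3+z_jp_j .$$
Then $\|p_j\|\le C\mathcal D^{1/2}$.

**Lemma 4.** *We have*
$$\partial_te_j+\partial_x(\lambda_je_j+q_j)=\Sigma_j=-\zeta_{j,x}(\mathsf B\zeta_x)_j+\Sigma_j^0+\Sigma_j^1, \tag{4.3}$$
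*where*
$$\Sigma_j^0=\begin{cases}\frac12\rho_jz_j^2-\dot X_j\rho_jz_j,&j\in\mathcal S,\\-\frac12\rho_jz_j^2,&j\in\mathcal R,\\0,&\text{otherwise},\end{cases}$$
$$\|\Sigma_j^1\|_{L^1}\le C\mathcal D^{1/2}(T+K+Y)^{1/2}+C\mathfrak e. \tag{4.4}$$
*In particular, $\|\Sigma_j\|_{L^1}\le C(\mathcal D+\mathfrak e)$.*

*Proof.* Applying $l_j$ to (3.3) gives
$$z_{j,t}+(\lambda_jz_j+l_jN-l_jV)_x=(l_{j,t}+l_{j,x}A)v+l_{j,x}(N-V)+l_jF_0 .$$
Multiply by $z_j$ and use (4.1). This gives the balance law with
$$\Sigma_j=z_{j,x}p_j-z_j\sum_{k\ne j}(c_{jk}z_k^2)_x-z_jl_{j,x}V+z_jl_jF_0+\Omega_j,$$
$$\Omega_j=-\tfrac12\lambda_{j,x}z_j^2-\tfrac16\gamma_{j,x}z_j^3+z_j(l_{j,t}+l_{j,x}A)v+z_jl_{j,x}N .$$
Call a term *acceptable* if it obeys the bound (4.4). We treat the terms in order.

- By (3.7) and (4.2), $z_{j,x}p_j+\zeta_{j,x}(\mathsf B\zeta_x)_j$ is acceptable.
- For $k\ne j$, $|z_j(c_{jk}z_k^2)_x|\le C\chi(|z_x|+\rho|z|)$, which is acceptable.
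- The terms $z_jl_{j,x}V$ and $z_jl_j\mathcal E$ are $O(\mathfrak e)$ in $L^1$, by (2.7) and (3.4)–(3.6).
- For $i\in\mathcal S$, the term $\dot X_iz_jl_jU_{i,x}$ equals $-\mathbf 1_{i=j}\dot X_i\rho_iz_i+O(\varepsilon|\dot X_i|\rho_i|z|)$. The remainder is acceptable, because $|\dot X_i|\int\rho_i|z|\le\int\rho_i|z|^2\le G+T$.

It remains to treat $\Omega_j$. Using $v=\sum z_kr_k(\bar u)$, write it as $\Omega_j(\bar u,z)[\bar u_x,\bar u_t]$. Here $\Omega_j(a,z)$ is a linear form, and both it and its $a$-derivative are $O(|z|^2)$. By linearity, $\Omega_j$ is a sum of contributions of the individual waves. In view of (2.4), we compute
$$\begin{aligned}\Omega_{ij}(a,z):={}&\Omega_j(a,z)[\mathbf r_i(a)]\\={}&-\tfrac12(D\lambda_jr_i)z_j^2-\tfrac16(D\gamma_jr_i)z_j^3+z_j(Dl_jr_i)\Big[\sum_{k\ne i}(\lambda_k-\lambda_i)z_kr_k+N\Big],\end{aligned}$$
with all coefficients evaluated at $a$. Write $z^\perp=(z_k)_{k\ne i}$.

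For $i\in\mathcal S\cup\mathcal R$ we have $\gamma_i=1$, so
$$\Omega_{ij}=-\tfrac12\mathbf 1_{i=j}z_i^2+O(|z||z^\perp|+|z|^3).$$
By (2.4), this wave contributes the quadratic part of $\Sigma_j^0$ when $j=i$, together with $O(\rho_i|z||z^\perp|+\varepsilon\rho_i|z|^2)$. The latter is acceptable.

For $i\in\mathcal C$, the functions $\lambda_i$, $l_i$ and $\gamma_i=0$ are constant on the segment. Hence $\Omega_{ii}(\hat U_i,z)=0$. For $j\ne i$ we have $|\Omega_{ij}|\le C(|z^\perp|^2+|z|\chi)$. Also $|\bar u-\hat U_i|\le d_i+C\tau^{-1/2}$. The contribution of this wave is therefore at most
$$C\rho_i\big(|z^\perp|^2+|z|\chi+(\tau^{-1/2}+d_i)|z|^2\big).$$
By (2.5), its integral is at most $C(T+K+\|\rho v\|Y^{1/2}+\kappa\|v\|_{L^\infty}^2)$, which is acceptable. ∎

### 4.3 Interaction potentials

Let $\Pi_i=\int_{-\infty}^x\rho_i$, and define
$$\mathcal I=\sum_{j<k}\iint_{x>x'}e_j(x)e_k(x')\,dx\,dx',\qquad\mathcal W=\sum_{i\ne j}\operatorname{sgn}(i-j)\int\Pi_ie_j .$$

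**Lemma 5.** *We have $\mathcal I+|\mathcal W|\le C\varepsilon\|v\|^2$, and*
$$\mathcal I'+cY\le C\mathfrak e,\qquad\mathcal W'+cT\le C\mathfrak e .$$

*Proof.* The first bound is immediate. By (4.3),
$$\mathcal I'\le\sum_{j<k}\int\big[(\lambda_j-\lambda_k)e_je_k+q_je_k-q_ke_j\big]+C\|z\|^2\sum_j\|\Sigma_j\|_{L^1}.$$
For $j\ne k$ we have $|q_j|e_k\le C\varepsilon(\chi^2+\chi|p_j|)$. Strict hyperbolicity now gives the estimate for $\mathcal I$.

Next, $\partial_t\Pi_i=-a_i\rho_i$. The speed $a_i$ equals $\sigma_i+\dot X_i$ for a shock, $\omega$ for a rarefaction, and $\sigma_i+y/(2\tau)$ for a contact. Thus
$$\mathcal W'=\sum_{i\ne j}\operatorname{sgn}(i-j)\int\big[\rho_i(\lambda_j-a_i)e_j+\rho_iq_j+\Pi_i\Sigma_j\big].$$
The last two terms are $O(\mathfrak e)$, since $\int\rho_i|q_j|\le C\varepsilon T+\|\rho z\|\|p_j\|$ and $|\Pi_i|\le C\varepsilon$.

For shocks and rarefactions, $\operatorname{sgn}(i-j)(\lambda_j-a_i)\le-c$. For contacts, this quantity is at most $-c+Cy^2/\tau^2$ by Young's inequality. Since $\int\rho_iy^2/\tau^2\le C\delta/\tau\le C\kappa$, the extra term is $O(\kappa\|v\|_{L^\infty}^2)=O(\mathfrak e)$. ∎

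### 4.4 Contacts

**Lemma 6.** *There is a functional $\mathcal J$ with $0\le\mathcal J\le C\varepsilon\|v\|^2$ and $-\mathcal J'+cK\le C\mathfrak e$.*

*Proof.* Fix $i\in\mathcal C$. Let $\ell$ be the constant value of $l_i$ on the segment, and put
$$h=h_i,\qquad\tilde z=\ell v,\qquad\mu=\int h\tilde z .$$
Since $h_t+\sigma_ih_x=h_{xx}/(4\alpha)$, equation (3.3) gives
$$\mu'=\int h_x\Xi+\int h\,\ell F_0,\qquad\Xi=\ell(A(\bar u)-\sigma_i)v+\ell N-\ell V-\frac{\tilde z_x}{4\alpha}.$$
The functions $\ell(A-\sigma_i)$, $\ell-l_i$ and $\gamma_i$ all vanish at $\hat U_i$, and $|\bar u-\hat U_i|\le d_i+C\rho_i$. By (4.1),
$$|\Xi|\le C\big(d_i|v|+|z^\perp|^2+\rho_i|v|+|M_i|+|V|+|v_x|\big).$$
Now $h_x^2\le C\tau^{-3/2}h$ and $\int h=1$. The Cauchy–Schwarz inequality gives
$$\tau^{3/2}\Big(\int h_x\Xi\Big)^2\le C\|v\|^2\int h\,(d_i^2+|z^\perp|^2)+C\mathcal D .$$
By Lemma 2, $\int hd_i^2\le C\kappa^2$ and $|\int h\,\ell F_0|\le C\tau^{-1/2}\kappa$. Also $\delta_i\int h|z^\perp|^2\le T$ and $\tau\le1/\kappa$. Hence
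$$\delta_i\tau^{3/2}(\mu')^2\le C(\varepsilon\mathcal D+\tau^{1/2}\kappa^2)\le C\mathfrak e .$$

Put $\mathcal J_i=\delta_i\tau^{1/2}\mu^2$. Since $\|h\|^2\le C\tau^{-1/2}$, we have $\mathcal J_i\le C\delta_i\|v\|^2$. Moreover,
$$\mathcal J_i'\ge\tfrac14\delta_i\tau^{-1/2}\mu^2-4\delta_i\tau^{3/2}(\mu')^2\ge\tfrac14\delta_i\tau^{-1/2}\mu^2-C\mathfrak e .$$

Finally, integrating $|\tilde z(x)-\tilde z(x')|^2\le|x-x'|\,\|\tilde z_x\|^2$ against $h(x)h(x')$ gives
$$\int h\tilde z^2\le\mu^2+C\tau^{1/2}\|v_x\|^2 .$$
Since $z_i=\tilde z+O(\varepsilon|z|)$, it follows that
$$\tau^{-1/2}\int\rho_iz_i^2\le C\delta_i\tau^{-1/2}\mu^2+C\varepsilon\mathcal D .$$
Take $\mathcal J=\sum_{i\in\mathcal C}\mathcal J_i$. ∎

### 4.5 The compensated energy

The quadratic form of $\mathsf B$ need not be positive, while (2.3) calls for the diagonal coefficient $b_i$. We therefore remove the off-diagonal part. Let $\Lambda=\operatorname{diag}(\lambda_j^*)$, and define a skew matrix by
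$$\mathsf K_{jk}=\frac{\mathsf B_{jk}+\mathsf B_{kj}}{\lambda_k^*-\lambda_j^*}\quad(j\ne k),\qquad\mathsf K_{jj}=0 .$$
Then
$$a\cdot(\mathsf B+\Lambda\mathsf K)a=\sum_jb_ja_j^2\qquad(a\in\mathbb R^n). \tag{4.5}$$
Set
$$E=\frac12\int\big(|z|^2+\zeta\cdot\mathsf K\zeta_x+\zeta_x\cdot\mathsf K\zeta_{xx}\big),\qquad\mathcal D_0=D_2+T+K+Y .$$

**Lemma 7.** *We have $E'+c\mathcal D\le C\mathcal D_0+C\mathfrak e$.*

*Proof.* Put $F=\zeta_t+\Lambda\zeta_x$. By (3.7),
$$\|F\|_{H^1}+\|\mathsf B\zeta_{xx}\|\le C(D_2^{1/2}+\mathfrak s).$$
Since $\mathsf K$ is skew, for $k=0,1$ we have
$$\frac12\frac d{dt}\int\partial_x^k\zeta\cdot\mathsf K\partial_x^{k+1}\zeta=-\int\partial_x^{k+1}\zeta\cdot\Lambda\mathsf K\partial_x^{k+1}\zeta+\int\partial_x^kF\cdot\mathsf K\partial_x^{k+1}\zeta .$$
Add these two identities to the integrals of (4.3). Apply (4.5) with $a=\zeta_x$ and with $a=\zeta_{xx}$; in the second case use the bound on $\mathsf B\zeta_{xx}$. We obtain
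$$E'\le-\sum_jb_j\|\zeta_{j,x}\|_{H^1}^2+\sum_j\int\Sigma_j^0+C\mathcal D^{1/2}\mathcal D_0^{1/2}+C\mathfrak e .$$

For $i\in\mathcal S$, (2.3), (3.1) and (3.7) give
$$\int\rho_iz_i^2\le m_i\dot X_i^2+b_i\|\zeta_{i,x}\|^2+C\mathfrak e .$$
Using three quarters of this inequality,
$$\int\Sigma_i^0=\frac12\int\rho_iz_i^2-m_i\dot X_i^2\le-\frac14\int\rho_iz_i^2+\frac34b_i\|\zeta_{i,x}\|^2+C\mathfrak e .$$
For $i\in\mathcal R$, the term $\Sigma_i^0$ already has the good sign. Therefore
$$E'+c(D_1+G)\le C\mathcal D^{1/2}\mathcal D_0^{1/2}+C\mathfrak e .$$
Since $\mathcal D=D_1+G+\mathcal D_0$, Young's inequality finishes the proof. ∎

## 5. Proof of the theorem

Let
$$\mathcal L=E+\Gamma\,(H+\mathcal I+\mathcal W-\mathcal J).$$
The functionals satisfy
$$E\ge c\|v\|^2-C\|v_x\|_{H^1}^2,\qquad H\ge c\|v_x\|_{H^1}^2-C\varepsilon\|v\|^2,$$
$$|E|+H\le C\|v\|_{H^2}^2,\qquad\mathcal I+|\mathcal W|+\mathcal J\le C\varepsilon\|v\|^2 .$$
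Fix $\Gamma$ large, independently of $\varepsilon$. For small $\varepsilon$ we then have $\mathcal L\simeq\|v\|_{H^2}^2$. By Lemmas 3, 5 and 6, a large $\Gamma$ also absorbs the term $C\mathcal D_0$ in Lemma 7. Thus
$$\mathcal L'+c\mathcal D\le C\Gamma(\varepsilon^{1/2}\mathcal D+\kappa^{4/3}).$$
Now fix $\varepsilon$ small enough to absorb the first term on the right.

We have $\int_0^\infty\kappa^{4/3}dt\le C\delta^{1/3}$. The tail bounds of Section 2 give $\|v(0)\|_{H^2}^2\le C(\mathcal N^2+\delta)$. Consequently, as long as (3.2) holds,
$$\|v(t)\|_{H^2}^2+\int_0^t\mathcal D\le C(\mathcal N^2+\delta^{1/3}).$$
Choose $\varepsilon_0$ so that the right side is at most $\varepsilon^2/4$ and $\delta+\max|u_i-u_*|\le\varepsilon$. By continuity, (3.2) holds throughout the interval of existence. Since $\bar u-u^s$ is bounded in $H^2$ on bounded time intervals, the solution is global. As $\delta_i\dot X_i^2\le CG$, this proves (1.4).

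By (3.7), $\|v_t\|\le C(\mathcal D^{1/2}+\kappa)$. Hence
$$\Big|\frac d{dt}\|v_x\|^2\Big|\le2\|v_{xx}\|\|v_t\|\le C(\mathcal D+\kappa^2).$$
Both $\|v_x\|^2$ and its derivative are integrable on $(0,\infty)$, so $\|v_x\|\to0$. Therefore $\|v\|_{L^\infty}^2\le\|v\|\|v_x\|\to0$, and $\dot X_i\to0$ by (3.1). This proves (1.5). The last assertion follows from the uniform convergence of the smoothed rarefactions to the fans. ∎

## 6. The bound can fail for a curved contact

Consider
$$p_t=p_{xx},\qquad q_t+(q-p^2)_x=q_{xx},\qquad u_\pm=(\pm a,a^2),$$
with $a>0$ arbitrarily small. The characteristic speeds are $0$ and $1$. The Riemann solution is a single contact along the parabola $q=p^2$. The function $\eta=q-p^2$ satisfies
$$\eta_t+\eta_x-\eta_{xx}=2p_x^2 .$$

For any data with $\mathcal N<\infty$ we have $p(s,\pm\sqrt s)\to\pm ca$ as $s\to\infty$. By Cauchy–Schwarz, the source has mass at least $ca^2s^{-1/2}$ in $|x|\le\sqrt s$ for large $s$.

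Let $t$ be large and $\sqrt t\le L\le t/4$. In Duhamel's formula, a fixed fraction of this mass, emitted during $L\le s\le2L$, lies in $\{L\le t-x\le2L\}$ at time $t$. The Duhamel term is nonnegative, so it has mass at least $ca^2L^{1/2}$ on this interval. Its squared $L^2$ norm there is thus at least $ca^4$. Summing over dyadic $L$ gives
$$\|\eta(t)\|\ge ca^2\sqrt{\log t}-\|\eta(0)\| .$$
So no such solution stays at bounded $L^2$ distance from a profile with values on the contact arc joining $u_-$ to $u_+$. The flatness hypothesis cannot simply be dropped from (1.4).
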